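\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{col}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Matricial fields from complex hyperbolic lattices]{Purely finite matricial fields from complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A countable group is \emph{purely finite field} (PFF) if it has unitary representations with finite image that converge strongly to its regular representation. We prove that an arithmetic lattice in $\SU(n,1)$ or $\SO(n,1)$ is PFF as soon as one of its congruence subgroups has positive first Betti number. The models are induced from random characters of congruence subgroups. The proof uses neither a splitting of the group nor free probability. It has the following consequences.
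\begin{enumerate}
\item Every complex hyperbolic arithmetic lattice of the first type, in every dimension, is PFF. This includes all Picard modular groups. In complex dimension at least two, none of these groups is virtually special.
\item Every arithmetic lattice in $\SO(n,1)$ with $n\neq 7$ is PFF.
\item In a congruence tower of compact ball quotients of the first type, random flat line bundles and random cyclic covers have asymptotically optimal new spectral gap.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Matricial fields}

The regular representation of a lattice in a simple Lie group is well understood through the harmonic analysis of the Lie group. Its finite dimensional representations are much more mysterious, and questions about their spectra quickly lead to the Ramanujan conjectures. Strong convergence passes information from the former to the latter.

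Let $\Gamma$ be a countable group with left regular representation $\lambda$. A sequence of finite dimensional unitary representations $\pi_m$ \emph{converges strongly} if
\begin{enumerate}
\item $\|\pi_m(z)\|\to\|\lambda(z)\|$ for every $z\in\C[\Gamma]$, and
\item the normalized trace of $\pi_m(\gamma)$ tends to $0$ for every $\gamma\neq1$.
\end{enumerate}
Following \cite{Mag25,GKMP}, we call $\Gamma$ \emph{purely matricial field} (PMF) if it has such a sequence. It is \emph{purely finite field} (PFF) if the $\pi_m$ can be taken with finite image, and \emph{purely permutation field} (PPF) if they can be taken to be permutation representations with the constants removed. PMF and PFF pass to subgroups and to finite index overgroups \cite[\S1.1 and Lemma 2.4]{GKMP}.

The weaker matricial field property asks only for approximate representations. Geometry needs the pure versions, because a true representation defines a flat bundle, and one with finite image defines a finite cover. This is how strong convergence produces optimal spectral gaps \cite{HM23,MT23} and closed minimal surfaces in spheres \cite{Song}.

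Free groups are PMF by Haagerup--Thorbj{\o}rnsen \cite{HT05} and PPF by Bordenave--Collins \cite{BC19}. Limit groups, and surface groups among them, are PPF \cite{LM25,MPvH}. Magee--Thomas proved PMF for right angled Artin groups \cite{MT23}. Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP} proved a permanence theorem for amalgams $G*_H(H\times L)$ and deduced that all virtually special groups are PFF. Further permanence results appear in \cite{GK26,GKM26}. In the other direction, $\mathrm{SL}_4(\Z)$ is not PMF \cite{MdlS}.

To our knowledge, every lattice in a noncompact simple Lie group that has so far been shown to be PMF is virtually special. The positive results are therefore confined to real hyperbolic geometry. Indeed, no lattice in $\SU(n,1)$ with $n\geq2$ virtually embeds in a right angled Artin group. For uniform lattices this is a theorem of Py \cite{Py13}, and non-uniform lattices contain Heisenberg groups.

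\subsection{Main results}

Let $G$ be $\SU(n,1)$ with $n\geq2$, or $\mathrm{Spin}(n,1)$ with $n\geq4$. Let $X$ be its symmetric space, scaled so that the maximum of the sectional curvature is $-1$. The volume entropy $h$ of $X$ is $2n$ in the first case and $n-1$ in the second.

Let $F$ be a totally real number field, and let $\bG$ be a simply connected, absolutely almost simple $F$-group such that $\bG(F\otimes\R)$ is the product of $G$ and a compact group. Embed the restriction of scalars of $\bG$ in $\GL_N$ over $\Q$, and put
\[
\Gamma(k)=\{\gamma\in\bG(F)\cap\GL_N(\Z):\gamma\equiv1\bmod k\}.
\]
For $k\geq3$ this group is neat and projects isomorphically onto a lattice in $G$. Up to conjugacy, every arithmetic lattice in $G$ is commensurable with one of this form. For a finitely generated group $\Lambda$, let $\T(\Lambda)$ be the identity component of $\mathrm{Hom}(\Lambda,U(1))$. It is a torus of dimension $b_1(\Lambda)$.

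\begin{thm}\label{main}
Suppose that $\Gamma=\Gamma(k)$, with $k\geq3$, satisfies $b_1(\Gamma)>0$. Then $\Gamma$ is PFF. More precisely, there is a multiple $D$ of $k$ such that the following hold for $\Gamma_m=\Gamma(D^m)$ and $\pi_\chi=\Ind_{\Gamma_m}^\Gamma\chi$.
\begin{enumerate}
\item If $\chi_m$ is Haar distributed in $\T(\Gamma_m)$, then almost surely $\pi_{\chi_m}$ converges strongly.
\item Suppose that $\Gamma$ is uniform, and let $q_m\in[m^3,2m^3]$ be prime. If $\chi_m$ is uniformly distributed in $\{\chi\in\T(\Gamma_m):\chi^{q_m}=1\}$, then almost surely $\bigoplus_{j=1}^{q_m-1}\pi_{\chi_m^j}$ converges strongly.
\end{enumerate}
\end{thm}

The hypothesis has been verified for large classes of lattices by automorphic and geometric methods. An arithmetic lattice in $\SU(n,1)$ is of the \emph{first type} if $\bG$ is the special unitary group of a Hermitian form over a CM field. Lattices of this type exist in every dimension, both uniform and non-uniform. All non-uniform arithmetic lattices are of this type, including the Picard modular groups.

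\begin{col}\label{examples}
The following groups are PFF:
\begin{enumerate}
\item arithmetic lattices of the first type in $\SU(n,1)$ and $\mathrm{PU}(n,1)$, for $n\geq2$;
\item all arithmetic lattices in $\SO(n,1)$, for $n\geq2$ and $n\neq7$;
\item graph products of groups from \textup{(1)} and \textup{(2)}.
\end{enumerate}
\end{col}

For the lattices in (1), even PMF seems not to have been known in a single case. In (2), the lattices defined by quadratic forms were already covered by \cite{BHW,GKMP}. The new cases are those defined over quaternion algebras, which exist in every odd dimension $n\geq5$.

The models in Theorem \ref{main} are induced from characters, so the geometric consequences concern line bundles and cyclic covers. The bottom of the $L^2$ spectrum of $X$ is $h^2/4$, which equals $n^2$ for complex hyperbolic $n$-space.

\begin{col}\label{gap}
Let $\Gamma$ be as in Theorem \ref{main} and uniform, and put $M_m=\Gamma_m\backslash X$. The following hold almost surely.
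\begin{enumerate}
\item The lowest Laplace eigenvalue of a Haar random flat line bundle $\chi_m\in\T(\Gamma_m)$ over $M_m$ tends to $h^2/4$.
\item For large $m$, the random character in Theorem \ref{main}\textup{(2)} defines a connected cyclic cover of $M_m$ of degree $q_m$. This cover has no new Laplace eigenvalue below $h^2/4-o(1)$.
\end{enumerate}
\end{col}

The value $h^2/4$ is optimal, since the injectivity radius of $M_m$ tends to infinity.

\subsection{Comments to the reader}

\subsection*{Scope}
The method needs first cohomology, so it says nothing about lattices with property (T). It also misses the arithmetic lattices whose congruence subgroups all have $b_1=0$. Examples come from division algebras in $\SU(n,1)$ \cite{Rog90,Clo93} and from triality in $\SO(7,1)$ \cite{BC17}. Arithmeticity is used through Hecke operators, and we do not treat non-arithmetic lattices.

We also do not prove PPF. Theorem \ref{main}(2) is a relative form of it: the representation there is $\ell^2(\Gamma/\ker\chi_m)\ominus\ell^2(\Gamma/\Gamma_m)$.

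\subsection*{The matrix models}
Each $\pi_\chi(\gamma)$ is the permutation matrix of $\gamma$ on $\Gamma/\Gamma_m$, with its nonzero entries replaced by values of $\chi$. The permutations are deterministic and only the phases are random. The $b_1(\Gamma_m)$ independent parameters are far fewer than the nonzero entries, so the phases are highly dependent.

\subsection*{Insights into Theorem \ref{main}}
Averaging over $\chi$ turns the moments of $\pi_\chi(z)$ into return amplitudes in a virtually abelian quotient $\bar\Gamma$ of $\Gamma$. This quotient is amenable, so its regular representation is far from $\lambda$. However, the moment method only explores a ball in $\bar\Gamma$ of radius polylogarithmic in $[\Gamma:\Gamma_m]$. We show that on such a ball the norm of $z$ is at most $\|\lambda(z)\|+o(1)$.

For a free group, an element of $\bar\Gamma$ is a flow on a finite graph of large girth, and a short word gives a flow with small support. Seen from the end of the word, this support is an almost equivariant probability measure on the tree. Fell's absorption principle then gives the bound.

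For a ball quotient, we replace the flow by a harmonic $1$-form on $X$ and small support by an $L^p$ bound. To get this bound, we start from one cohomology class and use all of its Hecke translates at once. Their joint covariance is almost $G$-invariant on a ball of radius proportional to $\log[\Gamma:\Gamma_m]$, and the invariant covariance can be computed.

\subsection*{Earlier ideas}
The closest precedents we know are the random signings of graphs with few short cycles, due to Mohanty--O'Donnell--Paredes \cite{MOP} and O'Donnell--Wu \cite{OW}, and the cyclic lifts of \cite{ACKM}. Those works use independent phases on the edges of a graph. Producing cohomology from commensurator translates is classical, see \cite{Ven08}, and effective equidistribution of Hecke points is the subject of \cite{COU}. Our limiting covariance comes from a proper affine action of $G$, in the tradition of \cite{FH74}. Related proper actions on $L^p$ spaces appear in \cite{CTV}. Combining almost equivariant vectors with Fell's principle is standard for amenable actions \cite[Chapter 4]{BO}. Fell's principle is also a key step in \cite{GKMP}.

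\section{Proof of main result}

Fix $\Gamma$ as in Theorem \ref{main}, a nonzero homomorphism $c:\Gamma\to\Z$, and a point $o\in X$. Write $M=\Gamma\backslash X$, $B_r=B(o,r)$ and $|\gamma|=d(o,\gamma o)$. The Haar measure on $\Gamma\backslash G$ has mass one, and $\Delta=\operatorname{div}\operatorname{grad}$. Constants $C$ may change from line to line but never depend on $m$. We use that $h\geq3$, and that both $\operatorname{vol}B_r$ and $\#\{\gamma:|\gamma|\leq r\}$ are at most $Ce^{hr}$.

Harmonic functions on $X$ have the mean value property. Fix a smooth kernel $\theta(x,x')$ that depends only on $d(x,x')$, vanishes for $d(x,x')\geq1$, and has integral one in $x'$. For a harmonic function $f$, scalar or Hilbert space valued,
\begin{equation}\label{mean}
df(x)=\int_X d_x\theta(x,x')\,f(x')\,dx',\qquad\text{and}\qquad\int_X d_x\theta(x,x')\,dx'=0 .
\end{equation}

We begin with a harmonic representative of $c$. When $M$ is compact, the next lemma is Hodge theory.

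\begin{lem}\label{harmonic}
There is a harmonic function $u:X\to\R$ with $u(\gamma x)=u(x)+c(\gamma)$ for all $\gamma\in\Gamma$, and $du\in L^{5/2}(M)$.
\end{lem}

\begin{proof}
Since $\Gamma$ is neat, the stabilizer of each cusp is a lattice in a horospherical nilpotent group. The restriction of $c$ to this lattice extends to a homomorphism from the nilpotent group to $\R$. This extension is a real linear function $u_0$ of the horizontal coordinates of the upper half space, or of the Siegel domain. It is harmonic and equivariant on the horoball, and constant along the geodesics going into the cusp. At depth $t$ we have $|du_0|\leq Ce^{t}$, while the cross section has volume $Ce^{-ht}$. Extend $u_0$ from deep horoballs to a smooth equivariant function on $X$. Then $du_0\in L^{5/2}(M)$, because $h\geq3$.

The function $\varphi_0=\Delta u_0$ descends to $M$ and has compact support. It has mean zero by the divergence theorem. By the Poincar\'e inequality on a compact connected domain, $\varphi\mapsto\int_M\varphi_0\varphi$ is bounded on the Hilbert space of functions with $d\varphi\in L^2(M)$, modulo constants. Hence there is a function $v$ in this space with $\int\langle dv,d\varphi\rangle=-\int\varphi_0\varphi$ for all such $\varphi$. It is smooth and $\Delta v=\varphi_0$.

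If $\varphi_0=0$, take $v=0$. Otherwise, testing against $(\pm v-\max_{\operatorname{supp}\varphi_0}|v|)_+$ shows that $v$ is bounded. Interior estimates on $X$ then show that $dv$ is bounded. Put $u=u_0-v$.
\end{proof}

The following spectral gap is well known, compare \cite{COU}. We include the short proof.

\begin{lem}\label{hecke}
There is a finitely supported probability measure $\mu$ on $\Gamma\backslash\bG(F)$, invariant under right multiplication by $\Gamma$, such that the operator
\[
T\varphi(g)=\sum_{\Gamma a}\mu(\Gamma a)\,\varphi(ag)
\]
preserves integrals on $\Gamma\backslash G$ and has norm at most some $\kappa\in(0,1)$ on the mean zero part of $L^2(\Gamma\backslash G)$.
\end{lem}

\begin{proof}
Write $\Gamma=\bG(F)\cap K_f$ with $K_f$ compact open in $\bG(\A_f)$. By strong approximation \cite[Theorem 7.12]{PR}, $\bG(F)$ is dense in $\bG(\A_f)$. So $L^2(\Gamma\backslash G)$ is the subspace of $L^2(\bG(F)\backslash\bG(\A))$ fixed by $K_f$ and by the compact archimedean factors.

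Choose a finite place $v$ at which $\bG$ splits and $K_f=K_v\times K^v$. The group $\bG(F_v)$ is almost simple of rank at least two, so it has property (T) \cite[Theorem 1.6.1]{BHV}. By strong approximation again, $\bG(F)\bG(F_v)$ is dense in $\bG(\A)$. Hence the only functions fixed by $\bG(F_v)$ are the constants.

Let $\Omega\supset K_v$ be a compact, symmetric, $K_v$-bi-invariant generating set of $\bG(F_v)$. The average of the right translations by $\Omega$ has norm less than one on mean zero functions \cite[Appendix G.4]{BHV}. It preserves integrals and the subspace $L^2(\Gamma\backslash G)$. Each of the finitely many cosets in $\Omega K_f/K_f$ has the form $a^{-1}K_f$ for a unique $\Gamma a\in\Gamma\backslash\bG(F)$. Take $\mu$ to be uniform on these $\Gamma a$. Then $T$ is the average just described.
\end{proof}

The power $T^m$ is given in the same way by a finitely supported, right $\Gamma$-invariant probability measure $\mu_m$. Choose an integer $D_0\geq1$ that clears the denominators of $a$ and $a^{-1}$ for every $\Gamma a$ in the support of $\mu$, and put $D=kD_0^2$. Then $D_0^m$ does the same for $\mu_m$. Hence $\Gamma_m=\Gamma(D^m)$ satisfies
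\begin{equation}\label{level}
a\Gamma_ma^{-1}\subset\Gamma\quad\text{for }\Gamma a\in\operatorname{supp}\mu_m,\qquad[\Gamma:\Gamma_m]\leq D^{mN^2}.
\end{equation}

Let $\cH_m$ be the finite dimensional real Hilbert space $L^2(\mu_m)$. Define a harmonic map $f_m:X\to\cH_m$, an orthogonal representation $\rho_m$ of $\Gamma$, and a map $b_m:\Gamma\to\cH_m$ by
\[
f_m(x)(\Gamma a)=u(ax)-u(ao),\qquad(\rho_m(\gamma)\xi)(\Gamma a)=\xi(\Gamma a\gamma),\qquad b_m(\gamma)=f_m(\gamma o).
\]
Then $\gamma\cdot\xi=\rho_m(\gamma)\xi+b_m(\gamma)$ is an affine isometric action of $\Gamma$, and $f_m(\gamma x)=\gamma\cdot f_m(x)$. By \eqref{level},
\begin{equation}\label{integral}
b_m(\gamma)(\Gamma a)=c(a\gamma a^{-1})\in\Z\qquad\text{for }\gamma\in\Gamma_m .
\end{equation}

We compare $f_m$ with the map
\[
f_\infty:X\to L^2(\Gamma\backslash G),\qquad f_\infty(x)(g)=u(gx)-u(go).
\]
Integrating $du$ along a geodesic and applying Minkowski's inequality gives
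\begin{equation}\label{mink}
\big\|g\mapsto u(gx)-u(gy)\big\|_{L^{5/2}(\Gamma\backslash G)}\leq C\,d(x,y).
\end{equation}
So $f_\infty$ is well defined and Lipschitz. It has the mean value property, and hence is smooth and harmonic. For $m\leq\infty$, let $K_m(x,y)$ be the bilinear form $\langle df_m(x),df_m(y)\rangle$ on $T_xX\times T_yX$. Thus
\[
K_m(x,y)=-\tfrac12\,d_xd_y\|f_m(x)-f_m(y)\|^2 .
\]

\begin{lem}\label{limit}
There is a function $\psi$ such that $\|f_\infty(x)-f_\infty(y)\|^2=\psi(d(x,y))$, $\psi'\geq0$ and $\inf_{r\geq1}\psi'(r)>0$. Moreover $|K_\infty(x,y)|\leq Ce^{-d(x,y)}$.
\end{lem}

\begin{proof}
The Haar measure is $G$-invariant, and $G$ is transitive on pairs of points at a given distance. So $\psi$ exists. The function $|df_\infty|^2$ is constant and equal to the mean $\sigma$ of $|du|^2$ over $M$. This mean is positive because $c\neq0$. Since $f_\infty$ is harmonic, $\Delta\|f_\infty\|^2=2\sigma$.

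The area of the sphere of radius $r$ is proportional to $J(r)=\sinh^{n-1}r$ in the real case, and to $J(r)=\sinh^{2n-1}r\cosh r$ in the complex case. The divergence theorem gives
\[
\psi'(r)=\frac{2\sigma}{J(r)}\int_0^rJ(t)\,dt,\qquad\psi''=2\sigma-\frac{J'}{J}\psi' .
\]
Thus $\psi'(r)>0$ for $r>0$. Since $h>2$, we get $\psi'(r)=2\sigma/h+O(e^{-2r})$ and $\psi''(r)=O(e^{-2r})$ as $r\to\infty$.

Now let $r=d(x,y)$. Then $-2K_\infty=\psi''\,d_xr\otimes d_yr+\psi'\,d_xd_yr$. The formula for Jacobi fields in $X$ gives $|d_xd_yr|\leq1/\sinh r$. This proves the bound for $r\geq1$. For $r\leq1$, use $|K_\infty|\leq\sigma$.
\end{proof}

\begin{lem}\label{approx}
There is $\delta>0$ such that, with $R=\delta m$ and $m$ large,
\[
|K_m(x,y)-K_\infty(x,y)|\leq e^{-4R}\qquad\text{for all }x,y\in B_{2R}.
\]
\end{lem}

\begin{proof}
Put $E_m(x,y)=\|f_m(x)-f_m(y)\|^2-\psi(d(x,y))$, a $\Gamma$-invariant function on $X\times X$. For fixed $x$ and $y$, the function $\varphi(g)=(u(gx)-u(gy))^2$ has mean $\psi(d(x,y))$. Also
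\[
T^m\varphi(g)=\|f_m(gx)-f_m(gy)\|^2 .
\]
The operator $\varphi\mapsto T^m\varphi-\int\varphi$ has norm at most $2$ on $L^1$ and at most $\kappa^m$ on $L^2$. By interpolation, its norm on $L^{5/4}$ is at most $2\kappa^{2m/5}$. So \eqref{mink} gives
\[
\int_{\Gamma\backslash G}|E_m(gx,gy)|\,dg\leq C\kappa^{2m/5}d(x,y)^2 .
\]
Take $x=o$ and integrate over $y\in B_{2r}$. This yields
\[
\int_M\int_{B(x,2r)}|E_m(x,y)|\,dy\,dx\leq C\kappa^{2m/5}r^2e^{2hr}.
\]
The ball $B_r$ covers each point of $M$ at most $Ce^{2hr}$ times. Hence
\[
\int_{B_r\times B_r}|E_m|\leq C\kappa^{2m/5}e^{5hr}.
\]

Apply \eqref{mean} to $f_m$ and to $f_\infty$. Terms that depend on only one of the two variables integrate to zero, so
\[
K_m(x,y)-K_\infty(x,y)=-\frac12\iint d_x\theta(x,x')\otimes d_y\theta(y,y')\,E_m(x',y')\,dx'\,dy' .
\]
For $x,y\in B_{2R}$, we take $r=2R+1$ and obtain the bound $C\kappa^{2m/5}e^{10hR}$. It suffices to choose $\delta$ with $(10h+5)\delta<\frac25\log(1/\kappa)$.
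\end{proof}

From now on $R=\delta m$ and $p=2h+2$. We drop the index $m$ from $f_m$, $\rho_m$ and $b_m$. To $\xi\in\cH_m$ we attach the $1$-form $\omega_\xi=d\langle\xi,f(\cdot)\rangle$ on $X$. It is the differential of a harmonic function, and it is linear in $\xi$. Equivariance of $f$ gives
\begin{equation}\label{equiv}
\omega_{\rho(\gamma)\xi}=\gamma_*\omega_\xi,\qquad\omega_{\gamma\cdot\xi}=\gamma_*\omega_\xi+\omega_{b(\gamma)} .
\end{equation}
These forms play the role of flows on a graph. The next lemma says that short vectors give sparse forms, and that the form of a long geodesic has large mass near its endpoint.

\begin{lem}\label{forms}
For all large $m$ the following hold.
\begin{enumerate}
\item $|df|\leq C$ on $B_{2R}$, and $\|\omega_\xi\|_{L^p(B_{2R})}\leq C\|\xi\|$ for every $\xi\in\cH_m$.
\item If $2\leq r\leq d(o,x)\leq2R$, then $\|\omega_{f(x)}\|_{L^p(B(x,r))}\geq C^{-1}\lfloor r/2\rfloor^{1/p}$.
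\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemmas \ref{limit} and \ref{approx}, $|K_m(x,y)|\leq Ce^{-d(x,y)}$ on $B_{2R}\times B_{2R}$. Taking $x=y$ bounds $df$.

Let $V\xi=\omega_\xi$, viewed as a map from $\cH_m$ to $L^p$ forms on $B_{2R}$. The operator $VV^*:L^{p'}\to L^p$ has kernel $K_m$. Young's inequality for integral kernels gives
\[
\|V\|^2=\|VV^*\|\leq\sup_{x\in B_{2R}}\|K_m(x,\cdot)\|_{L^{p/2}(B_{2R})} .
\]
The right side is bounded independently of $m$, because $p/2>h$.

(2) Let $x(t)$, $0\leq t\leq t_0$, be the unit speed geodesic from $o$ to $x$. Since $f(o)=0$,
\[
\omega_{f(x)}(\dot x(s))=\int_0^{t_0}K_m(\dot x(t),\dot x(s))\,dt .
\]
By Lemma \ref{approx}, replacing $K_m$ with $K_\infty$ changes the integral by at most $2Re^{-4R}$. After the replacement, the integral equals
\[
\frac{d}{ds}\big\langle f_\infty(x)-f_\infty(o),f_\infty(x(s))\big\rangle=\tfrac12\big(\psi'(s)+\psi'(t_0-s)\big).
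\]
By Lemma \ref{limit}, it follows that $|\omega_{f(x)}(x(s))|\geq C^{-1}$ for $1\leq s\leq t_0$ and $m$ large.

By \eqref{mean} and the Poincar\'e inequality, $|\omega_\xi(y)|\leq C\|\omega_\xi\|_{L^p(B(y,1))}$ for all $\xi$ and $y$. Apply this at $y=x(t_0-2j+1)$ for $1\leq j\leq\lfloor r/2\rfloor$. The unit balls around these points are disjoint and lie in $B(x,r)$. Summing the $p$-th powers proves the claim.
\end{proof}

Let $Z=X\sqcup\Gamma$, with Riemannian measure on $X$ and counting measure on $\Gamma$. Put $|z|=d(o,z)$ for $z\in X$, and $Z_r=\{z\in Z:|z|\leq r\}$. Since $\Gamma$ acts freely and properly on $Z$, the translation representation $U$ on $L^2(Z)$ is a multiple of $\lambda$. The next lemma is the heart of the proof.

\begin{lem}\label{key}
Let $S\subset\Gamma$ be finite and let $\epsilon>0$. For all large $m$ there are unit vectors $\eta_\xi\in L^2(Z)$, indexed by $\xi\in\cH_m$, such that
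\[
\|\eta_{s\cdot\xi}-U(s)\eta_\xi\|\leq\epsilon\qquad\text{whenever }s\in S\text{ and }\|\xi\|\leq m^3 .
\]
\end{lem}

\begin{proof}
Let $L=\max_{s\in S}|s|$. By Lemma \ref{forms}(1), there is a constant $C_S$ with $\|\omega_{b(s)}\|_{L^p(B_R)}\leq C_S$ for all $s\in S$ and all large $m$. We choose three parameters, all independent of $m$:
\begin{itemize}
\item $A\geq1$ such that $2p(2C_S+3)/A\leq\epsilon$;
\item $r\geq2$ such that the lower bound in Lemma \ref{forms}(2) is at least $2A$;
\item $t>0$ such that $e^{tr}\leq2$ and $e^{tL}-1\leq1/A$.
\end{itemize}
We take $m$ so large that $R\geq r+L$.

When $\omega_\xi$ has large mass near $o$, we can obtain $\eta_\xi$ by normalizing it. To treat the other case as well, we mark the points where the mass is small. Call $\gamma\in\Gamma$ \emph{quiet for $\xi$} if
\[
\|\omega_{\xi-b(\gamma)}\|_{L^p(B(\gamma o,r))}<A .
\]
Define $\phi_\xi:Z\to[0,\infty)$ as follows. For $y\in X$, put $\phi_\xi(y)=|\omega_\xi(y)|$. For $\gamma\in\Gamma$, put $\phi_\xi(\gamma)=A$ if $\gamma$ is quiet for $\xi$, and $\phi_\xi(\gamma)=0$ otherwise. This function has three properties.

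First, it is equivariant up to a bounded error. We have $s\cdot\xi-b(s\gamma)=\rho(s)(\xi-b(\gamma))$. So $s\gamma$ is quiet for $s\cdot\xi$ exactly when $\gamma$ is quiet for $\xi$. Together with \eqref{equiv}, this gives
\begin{equation}\label{a}
\phi_{s\cdot\xi}(s\gamma)=\phi_\xi(\gamma),\qquad|\phi_{s\cdot\xi}(sy)-\phi_\xi(y)|\leq|\omega_{b(s)}(sy)|
\end{equation}
for $\gamma\in\Gamma$ and $y\in X$.

Second, it has large mass near $o$. Either the identity is quiet for $\xi$, or else $\|\omega_\xi\|_{L^p(B_r)}\geq A$. In both cases
\begin{equation}\label{b}
\|\phi_\xi\|_{L^p(Z_r)}\geq A .
\end{equation}

Third, it has controlled mass on the large ball. Suppose that $\gamma$ is quiet for $\xi$ and $r\leq|\gamma|\leq R+L$. Lemma \ref{forms}(2) and the triangle inequality give
\[
\|\omega_\xi\|_{L^p(B(\gamma o,r))}\geq2A-A=A .
\]
These balls lie in $B_{2R}$, and each point belongs to at most $Ce^{2hr}$ of them. So $A^p$ times the number of such $\gamma$ is at most $Ce^{2hr}\|\omega_\xi\|_{L^p(B_{2R})}^p$. There are at most $Ce^{hr}$ elements with $|\gamma|<r$. By Lemma \ref{forms}(1), we conclude that
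\begin{equation}\label{c}
\|\phi_\xi\|_{L^p(Z_{R+L})}\leq C'(1+\|\xi\|),
\end{equation}
where $C'$ depends on $A$ and $r$ but not on $m$.

Now let $w(z)=e^{-t|z|}\mathbf 1_{Z_R}(z)$ and $\zeta_\xi=w\phi_\xi$. By \eqref{b}, $\|\zeta_\xi\|_p\geq A/2$. For $s\in S$ the numbers $|sz|$ and $|z|$ differ by at most $L$. Hence
\[
|w(sz)-w(z)|\leq(e^{tL}-1)\,w(z)+e^{-t(R-L)}\mathbf 1_{Z_{R+L}}(z),
\]
where the last term covers the case that exactly one of $z$ and $sz$ lies in $Z_R$. Write
\[
\zeta_{s\cdot\xi}(sz)-\zeta_\xi(z)=w(sz)\big(\phi_{s\cdot\xi}(sz)-\phi_\xi(z)\big)+\big(w(sz)-w(z)\big)\phi_\xi(z).
\]
For $\|\xi\|\leq m^3$, the bounds \eqref{a} and \eqref{c} give
\[
\|\zeta_{s\cdot\xi}-U(s)\zeta_\xi\|_p\leq C_S+\frac{\|\zeta_\xi\|_p}{A}+C'e^{-t(\delta m-L)}(1+m^3).
\]
The last term is at most $1$ for large $m$. The whole right side is then at most $(2C_S+3)\|\zeta_\xi\|_p/A$. Therefore the normalized functions $\hat\zeta_\xi=\zeta_\xi/\|\zeta_\xi\|_p$ satisfy
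\[
\|\hat\zeta_{s\cdot\xi}-U(s)\hat\zeta_\xi\|_p\leq2(2C_S+3)/A\leq\epsilon/p .
\]

Put $\eta_\xi=\hat\zeta_\xi^{\,p/2}$. For nonnegative unit vectors $\alpha,\beta\in L^p$, the mean value theorem and H\"older's inequality give $\|\alpha^{p/2}-\beta^{p/2}\|_2\leq p\|\alpha-\beta\|_p$. This completes the proof.
\end{proof}

We are ready for the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
We prove (1) and (2) together. Let $\mathcal T_m$ be the group from which $\chi_m$ is drawn, and let $N_m\subset\Gamma_m$ be the intersection of the kernels of its elements. The group $\mathcal T_m$ is invariant under conjugation by $\Gamma$, so $N_m$ is normal in $\Gamma$. Let $\bar\lambda$ be the representation of $\Gamma$ on $\ell^2(\Gamma/N_m)$. The formula for an induced character gives
\begin{equation}\label{trace}
\E\Tr\pi_{\chi_m}(\gamma)=[\Gamma:\Gamma_m]\,\mathbf 1_{N_m}(\gamma)=[\Gamma:\Gamma_m]\,\langle\bar\lambda(\gamma)\delta_1,\delta_1\rangle .
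\end{equation}

Fix $\epsilon>0$ and a self-adjoint $z=\sum_s z_ss\in\C[\Gamma]$ with $\sum_s|z_s|\leq1$. Let $S$ be a finite symmetric set containing $1$ and the support of $z$. Put $\ell=m^2$.

We claim that, for large $m$, the cocycle $b$ vanishes on $N_m\cap S^{2\ell+1}$. By \eqref{integral}, each coordinate of $b$ is a homomorphism $\Gamma_m\to\Z$. In case (1), every such homomorphism vanishes on $N_m$. In case (2), its values on $N_m$ are divisible by $q_m\geq m^3$. But in this case $du$ is bounded, so for $\gamma\in S^{2\ell+1}$,
\[
|b(\gamma)(\Gamma a)|=|u(a\gamma o)-u(ao)|\leq\|du\|_\infty|\gamma|=O(m^2).
\]
The claim follows.

Let $Y$ be the image of $S^\ell$ in $\Gamma/N_m$. By the claim and the cocycle identity, $b$ descends to a map on $Y$. Moreover $b(sy)=s\cdot b(y)$ whenever $s\in S$ and both $y$ and $sy$ lie in $Y$. By Lemma \ref{forms}(1), $\|b(s)\|$ is bounded independently of $m$ for $s\in S$. So the cocycle identity gives $\|b(y)\|=O(\ell)$ on $Y$, which is at most $m^3$ for large $m$.

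Take the vectors of Lemma \ref{key} and define an isometry
\[
W:\ell^2(Y)\to\ell^2(\Gamma/N_m)\otimes L^2(Z),\qquad W\delta_y=\delta_y\otimes\eta_{b(y)} .
\]
Let $P$ be the projection of $\ell^2(\Gamma/N_m)$ onto $\ell^2(Y)$. For $s\in S$, the operator $W^*(\bar\lambda(s)\otimes U(s))W$ sends $\delta_y$ to $\langle U(s)\eta_{b(y)},\eta_{s\cdot b(y)}\rangle\delta_{sy}$ if $sy\in Y$, and to $0$ otherwise. The scalar is within $\epsilon$ of $1$. So this operator is within $\epsilon$ of $P\bar\lambda(s)P$ in norm. By Fell's absorption principle, $\bar\lambda\otimes U$ is a multiple of $\lambda$. Summing over $s$, we obtain
\[
\|P\bar\lambda(z)P\|\leq\|\lambda(z)\|+\epsilon .
\]

Since $\bar\lambda(z)^\ell\delta_1=(P\bar\lambda(z)P)^\ell\delta_1$, equations \eqref{level} and \eqref{trace} give
\[
\E\|\pi_{\chi_m}(z)\|^{2\ell}\leq\E\Tr\pi_{\chi_m}(z)^{2\ell}=[\Gamma:\Gamma_m]\,\|\bar\lambda(z)^\ell\delta_1\|^2\leq D^{mN^2}\big(\|\lambda(z)\|+\epsilon\big)^{2\ell}.
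\]
By Markov's inequality,
\[
\mathbb P\big(\|\pi_{\chi_m}(z)\|\geq\|\lambda(z)\|+2\epsilon\big)\leq D^{mN^2}\left(\frac{\|\lambda(z)\|+\epsilon}{\|\lambda(z)\|+2\epsilon}\right)^{2m^2}.
\]
This is summable in $m$. In case (2), each $\chi_m^j$ with $1\leq j<q_m$ has the same law as $\chi_m$. The bound remains summable after multiplication by $q_m$, so it controls the whole direct sum.

Let $\pi_m$ be the representation in (1) or (2). Apply the Borel--Cantelli lemma to a countable $\ell^1$-dense set of self-adjoint elements, and use $\|\pi_m(z)\|^2=\|\pi_m(z^*z)\|$. We find that, almost surely,
\[
\limsup_m\|\pi_m(z)\|\leq\|\lambda(z)\|\qquad\text{for every }z\in\C[\Gamma].
\]

The trace of $\pi_m(\gamma)$ vanishes for $\gamma\notin\Gamma_m$, and the $\Gamma_m$ decrease to the trivial group. So the normalized traces converge to the canonical trace $\tau$. This gives $\liminf_m\|\pi_m(z)\|\geq\tau((z^*z)^j)^{1/2j}$ for every $j$. The right side tends to $\|\lambda(z)\|$ as $j\to\infty$, because $\tau$ is faithful on $C^*_r(\Gamma)$. This proves (1) and (2).

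Finally, fix an outcome for which (1) holds, and enumerate $\Gamma$. Torsion points are dense in $\T(\Gamma_m)$. So there are characters $\chi'_m$ of finite order such that $\|\pi_{\chi'_m}(\gamma)-\pi_{\chi_m}(\gamma)\|\leq1/m$ for the first $m$ elements $\gamma$. The representations $\pi_{\chi'_m}$ still converge strongly. They consist of monomial matrices whose nonzero entries are roots of unity of a fixed order, so they have finite image. Hence $\Gamma$ is PFF.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
We use two known results. Every arithmetic lattice of the first type in $\SU(n,1)$ has a congruence subgroup with $b_1>0$, by Kazhdan and Shimura \cite{Kaz77,Shi79}. The same holds for every arithmetic lattice in $\SO(n,1)$ with $n\geq4$ and $n\neq7$ \cite{Mil76,LM93,RV93}.

Passing to a finite index subgroup does not decrease $b_1$, and congruence subgroups pull back to congruence subgroups of the simply connected cover. So in each case some $\Gamma(k)$ satisfies the hypothesis of Theorem \ref{main}. The given lattice and $\Gamma(k)$ have isomorphic finite index subgroups, so the lattice is PFF. Lattices in $\SO(2,1)$ and $\SO(3,1)$ are virtually special \cite{Ago13,Wise}, and hence PFF by \cite[Corollary 1.4]{GKMP}. This proves (1) and (2).

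All these groups are finitely generated and linear, so they are residually finite and exact \cite{GHW}. Graph products of exact, residually finite PFF groups are PFF \cite[Corollary 1.3]{GKMP}. This gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
We use the following induction principle \cite[Theorem 3.1]{Mag25}. If $\Gamma$ is a uniform lattice in $G$ and $\pi_m$ converges strongly, then for every $\varphi\in C_c(G)$ the norm of $\varphi$ in $\Ind_\Gamma^G\pi_m$ converges to its norm on $L^2(G)$.

Take $\varphi\geq0$ nonzero and bi-invariant under the stabilizer of $o$. It acts on a Laplace eigensection of eigenvalue $t$ by the spherical transform $\hat\varphi(t)$. This function is continuous and strictly decreasing on $[0,h^2/4]$, and $\hat\varphi(h^2/4)$ is the norm of $\varphi$ on $L^2(G)$. Hence the flat bundle on $M$ defined by $\pi_m$ has no eigenvalue below $h^2/4-o(1)$.

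For (1), take $\pi_m=\pi_{\chi_m}$. Sections of this bundle on $M$ are the same as sections of the line bundle $\chi_m$ on $M_m$, which gives the lower bound. For the upper bound, note that the injectivity radius of $M_m$ tends to infinity. So every compactly supported test function on $X$ can eventually be transplanted to a section of $\chi_m$ with the same Rayleigh quotient.

For (2), the functions on the cyclic cover split into sections of the line bundles $\chi_m^j$, for $0\leq j<q_m$. The new eigenvalues are those with $j\neq0$, and Theorem \ref{main}(2) applies to them. In particular $0$ is eventually not a new eigenvalue, so the cover is connected.
\end{proof}

\end{document}
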